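\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Det}{\mathcal{D}\mathrm{et}\,}

\begin{document}

\title[Monge--Amp\`ere equations without $C^{1,2/3+}$ solutions]
{A smooth Monge--Amp\`ere equation without local $C^{1,2/3+}$ very weak solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth function $f$ on the plane for which $\det D^2v=f$ has no very weak solution of class $C^{1,\theta}$, $\theta>\frac23$, in any neighbourhood of the origin. In particular, local solvability fails in $C^2$ and in $C^{1,1}$. The obstruction comes from thin regions of negative curvature. A flux identity, valid for rough solutions, shows that such a region cannot carry waves, whereas a small bump in $f$ forces it to carry one.
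\end{abstract}

\maketitle

\section{Introduction}

We ask whether the Monge--Amp\`ere equation
\begin{equation}\label{e:MA}
\det D^2v=f
\end{equation}
can always be solved near a given point of $\R^2$ when $f$ is smooth. Following \cite{Iw,LP}, a function $v\in W^{1,2}_{loc}$ is a \emph{very weak solution} of \eqref{e:MA} if
\[
\Det D^2v:=-\tfrac12\curl\curl(\nabla v\otimes\nabla v)=f
\]
in the sense of distributions. Improving on \cite{LP,CS}, Cao, Hirsch and Inauen \cite{CHI} proved that for $\theta<\frac13$ and $f\in L^{3/2}$ there are very weak solutions in $C^{1,\theta}$, and that they are uniformly dense among continuous functions. Our main result shows that above the exponent $\frac23$ there may be no solution at all.

\begin{theorem}\label{t:main}
There is $f\in C^\infty(\R^2)$, vanishing to infinite order at the origin, such that for every neighbourhood $U$ of the origin, equation \eqref{e:MA} has no very weak solution in $C^{1,\theta}(U)$ for any $\theta>\frac23$, and none in $W^{2,s}(U)$ for any $s>2$.

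The functions with this property form a residual subset of the Fr\'echet space of all $f\in C^\infty(\bar B_1)$ which vanish to infinite order at the origin.
\end{theorem}

The known rigidity theorems for $\theta>\frac23$ say that solutions are convex or concave when $f>0$ and developable when $f=0$, see \cite{LP,Pa}. They rule out density, but not existence. Let $\theta_*$ be the supremum of the $\theta\le1$ for which every smooth $f$ admits local $C^{1,\theta}$ solutions. Then \cite{CHI} and Theorem \ref{t:main} give
\[
\tfrac13\le\theta_*\le\tfrac23 .
\]
We are not aware of an earlier smooth $f$ for which \eqref{e:MA} has no local $C^2$ solution.

\subsection{Connection to isometric embeddings and to local solvability}
If $A$ is a symmetric matrix field with $-\curl\curl A=f$, then \eqref{e:MA} is locally equivalent to
\begin{equation}\label{e:vK}
\tfrac12\nabla v\otimes\nabla v+\operatorname{sym}\nabla w=A,
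\end{equation}
the small-slope form of the equation for isometric immersions of surfaces into $\R^3$. Theorem \ref{t:main} thus also gives a smooth $A$ for which \eqref{e:vK} has no local solution with $v\in C^{1,\theta}$, $\theta>\frac23$. For isometric immersions, flexibility holds below $\frac13$ by \cite{CHI2}, and rigidity of convex surfaces holds above $\frac23$ by the work of Borisov, see \cite{CDS}. An account of the threshold problem is given in \cite{In}.

Local solvability has been studied in parallel for the two equations, see \cite{HH}. Analytic data are covered by the Cauchy--Kovalevskaya theorem. Lin obtained local solutions of any prescribed finite regularity when the curvature is nonnegative \cite{Lin1}, or vanishes with nonzero gradient \cite{Lin2}. In the negative direction, Pogorelov \cite{Po} found a $C^{2,1}$ metric without local $C^2$ isometric immersions, see also \cite{NY}. Khuri \cite{Kh} found smooth equations of Monge--Amp\`ere type, with additional lower order terms, that have no local $C^3$ solution. Recently a smooth metric without local \emph{smooth} isometric immersions was constructed in \cite{OA}. All of these results concern solutions with at least two continuous derivatives.

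Two questions are left open here. We do not determine $\theta_*$, and we do not prove the analogue of Theorem \ref{t:main} for isometric immersions. Our proof uses exact identities which the lower order terms of the Darboux equation would disturb.

\subsection{Strategy of proof}
As in \cite{Po,NY}, the function $f$ is a sum of small patches accumulating at the origin. In each patch $f$ is a positive constant, except near certain thin \emph{wells} where it becomes negative. Consider a well lying along the $x$-axis of the $(x,t)$-plane. If $m=\partial_xv$ can be used as a coordinate, the partial Legendre transform $W$ of $v$ solves
\[
W_{tt}+\partial_m\big(g(W_m,t)\big)=0,\qquad \partial_xg=f .
\]
At an end of the well the linearized equation behaves like the Keldysh equation $\varphi_{tt}-(m\varphi_m)_m=0$. The separated solutions of this equation which decay on the elliptic side $m<0$ are singular at $m=0$. One therefore expects that no wave can travel along the well. But a tiny bump in $f$ next to the well must emit such a wave, and this is the contradiction we aim for.

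We cannot linearize, since $v$ has no second derivatives. Three arguments take the place of linearization. First, a pigeonhole argument over many scales and directions finds a well along which $\partial_xv$ increases by a definite amount. Second, we show that $\partial_xv$ is monotone in $x$ inside the well, although the equation is hyperbolic there. This is Lemma \ref{l:mono}, whose proof doubles the variables as in the theory of viscosity solutions \cite{CL}. Third, we compare $W$ with a smooth approximate solution by an exact flux identity, whose source term has a sign. This step combines the relative entropy method \cite{Da} with a multiplier argument in the spirit of \cite{Mo}. The exponent $\frac23$ enters only through Lemmas \ref{l:convex} and \ref{l:chain}.

\subsection{Organization of the paper}
Section \ref{s:prelim} collects the facts about rough solutions that we need. In Section \ref{s:patch} we construct a single patch, assuming Lemma \ref{l:mono}. Theorem \ref{t:main} is deduced in Section \ref{s:main}, and Lemma \ref{l:mono} is proved in Section \ref{s:mono}.

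\section{Preliminaries}\label{s:prelim}

\subsection{Notations}
Points of the plane are $z=(x,t)$, and we always write
\[
p=\partial_xv,\qquad q=\partial_tv .
\]
We denote the $C^k$ norm by $\|\cdot\|_k$, the H\"older seminorm by $[\,\cdot\,]_\theta$, and the open disc of radius $r$ by $B_r$. Rectangles are closed and have sides parallel to the axes in use. The right-hand side $f$ is always smooth.

A very weak solution is called \emph{admissible} if it is locally of class $C^{1,\theta}$ for some $\theta>\frac23$, or locally of class $W^{2,s}$ for some $s>2$. In both cases $\nabla v$ is locally H\"older continuous. The equation is invariant under rigid motions of the plane, under $v\mapsto-v$, and under the addition of affine functions. In particular, for every test function $\chi$ and every $\xi\in\R^2$,
\begin{equation}\label{e:weak}
\Big|\int\chi f\Big|\le C\|\chi\|_2\int_{\operatorname{supp}\chi}|\nabla v-\xi|^2 .
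\end{equation}

\subsection{Convexity}
We use the following known result.

\begin{lemma}\label{l:convex}
Let $v$ be admissible and let $G$ be a connected open set on which $f>0$. Then one of the functions $v,-v$ is strictly convex on every segment contained in $G$.
\end{lemma}

Local convexity up to a sign is proved in \cite[Theorem 1.4]{LP} and \cite{Pa} in the H\"older case, and in \cite{LMP}, following \v Sver\'ak, in the Sobolev case. For convex functions $\Det D^2v$ is the Monge--Amp\`ere measure. Strict convexity is then Alexandrov's theorem for planar convex functions whose Monge--Amp\`ere measure is bounded below, see \cite[Chapter 2]{Fi}.

\subsection{Mollification and the chain rule}
Let $v_\ell$ be a standard mollification of $v$ at scale $\ell$. The next lemma is the argument of \cite{CDS}.

\begin{lemma}\label{l:chain}
Let $v$ be admissible near a rectangle $R$. Suppose that $\Psi\in C^1(R\times\R^2)$ vanishes near $\{(z,\nabla v(z)):z\in\partial R\}$. Then
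\[
\lim_{\ell\to0}\int_R\Psi(z,\nabla v_\ell)\det D^2v_\ell=\int_R\Psi(z,\nabla v)\,f .
\]
\end{lemma}

\begin{proof}
In the Sobolev case $\det D^2v_\ell\to f$ in $L^1(R)$. In the H\"older case
\[
\det D^2v_\ell-f_\ell=\tfrac12\curl\curl\big((\nabla v\otimes\nabla v)_\ell-\nabla v_\ell\otimes\nabla v_\ell\big).
\]
By the commutator estimate \cite{CET,CDS}, the $C^1$ norm of the bracket is $O(\ell^{2\theta-1})$. The function $\Psi(z,\nabla v_\ell)$ vanishes near $\partial R$ and has gradient $O(\ell^{\theta-1})$. After one integration by parts the error is $O(\ell^{3\theta-2})$.
\end{proof}

\begin{lemma}\label{l:identity}
Let $v$ be admissible near a rectangle $R$ and let $\Phi=\Phi(p,t)\in C^3(\R^2)$. Suppose that $\Phi_p$ vanishes near $(p(z),t)$ for all $z=(x,t)\in\partial R$, and that $\Phi$ does so for $z$ on the horizontal sides. Then
\[
\int_R\big(\Phi_{tt}+f\,\Phi_{pp}\big)(p,t)\,dx\,dt=0 .
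\]
\end{lemma}

\begin{proof}
For smooth $v$ we have
\begin{equation}\label{e:forms}
dp\wedge dx+dq\wedge dt=0,\qquad dp\wedge dq=\det D^2v\;dx\wedge dt .
\end{equation}
Hence $d(\Phi_p\,dq-\Phi_t\,dx)=(\Phi_{tt}+\Phi_{pp}\det D^2v)\,dx\wedge dt$. Apply Stokes' theorem to $v_\ell$ and use Lemma \ref{l:chain}.
\end{proof}

\section{Patch Proposition}\label{s:patch}

The following proposition provides one patch of the function in Theorem \ref{t:main}.

\begin{proposition}\label{p:patch}
For every integer $k\ge1$ and every $M\ge1$ there is $f\in C_c^\infty(B_2)$ with $\|f\|_k\le1/M$ such that no admissible solution of \eqref{e:MA} in $B_2$ satisfies $[\nabla v]_{1/k}\le M$.
\end{proposition}

Its proof relies on the following monotonicity lemma, which is proved in Section \ref{s:mono}.

\begin{lemma}\label{l:mono}
Let $v$ be admissible near $R=[x_-,x_+]\times[t_-,t_+]$, with $f\ge-1$. Suppose that $v$ is strictly convex on all segments in some neighbourhood of $\partial R$.
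\begin{enumerate}
\item[(i)] If $(x,t),(x',t)\in R$ and $x\le x'$, then $p(x,t)-p(x',t)\le3(t_+-t_-)$.
\item[(ii)] Suppose in addition that $p$ is nondecreasing on every horizontal segment of $R$ on which $f\ge0$. Let $x_0,m_0\in\R$ be such that $f$ is nonincreasing in $x$ on $R\cap\{x\le x_0\}$, and $R\cap\{p<m_0\}\subset\{x\le x_0\}$. Then $\min(p,m_0)$ is nondecreasing in $x$ on $R$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:patch}]
The construction depends on a small parameter $\eps$. Constants $c,C>0$ may depend on $k$ and $M$ but not on $\eps$, and $o(1)$ refers to $\eps\to0$.

\medskip
\emph{Step 1: Parameters and construction.}
Let $O_1,O_2,O_3$ be the vertices of an equilateral triangle inscribed in $\partial B_{1/2}$, and let $O_4=0$. We call the six segments joining these points \emph{edges}. Put $d=1/100$. If $O_i$ is an endpoint of the edge $e$, let $I_{e,i}$ be the open segment of length $2d$ centred at $O_i$ on the line of $e$. The three segments at $O_i$ meet at angles of at least $30^\circ$, so the convex hull of any two of them contains $B_{d/4}(O_i)$. Fix closed discs $K_i\subset B_{d/8}(O_i)$ of a common radius $\rho$ which avoid these segments. Set
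\begin{gather*}
L=\log(1/\rho),\qquad\beta=k(1+L),\qquad\Gamma=\beta+L+1,\qquad D=\lfloor\log(1/\eps)\rfloor,\\
H=\eps^{1/4},\qquad T=\eps^{1/2},\qquad h=\eps^{k(\Gamma+2)} .
\end{gather*}

Choose even smooth functions $a,b:\R\to[0,1]$ as follows. The function $a$ is nonincreasing on $[0,\infty[$, equals $1$ on $[0,\frac1{16}]$ and vanishes on $[\frac18,\infty[$. The function $b$ is strictly decreasing on $[0,\frac12]$, vanishes on $[\frac12,\infty[$, and $b(0)=1$. Choose also a nonzero $\delta_0\in C_c^\infty(B_1)$ with $0\le\delta_0\le1$. The well and the bump are
\[
f_0(x,t)=1-2a(x)b(t/\eps),\qquad \delta(x,t)=h^k\,\delta_0\Big(\frac xh,\frac{t-3\eps/4}h\Big).
\]

To each edge we attach Cartesian coordinates $(x,t)$, centred at its midpoint, with the $x$-axis along the edge. Its endpoints then have $|x|\ge\frac14$. Put $f^{(0)}=1$, and define $f^{(j+1)}$ as follows. On the rectangle $\{|x|\le\frac18,\ |t|\le\eps\}$ of each edge it equals $f_0+\delta$. On each $K_i$ it equals $f^{(j)}$ composed with the homothety from $K_i$ onto $\bar B_1$. Elsewhere it equals $1$. These functions are smooth and take values in $[-1,2]$. The set $B_1\cap\{f^{(j)}>0\}$ is connected, since it is obtained by removing finitely many disjoint compact star-shaped sets from $B_1$.

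Fix $\chi_0\in C_c^\infty(B_2)$ with $\chi_0=1$ on $B_1$. Then
\[
\|\eps^{2\beta}\chi_0f^{(D)}\|_k\le C\eps^{2\beta}(\eps\rho^D)^{-k}\le C\eps^\beta .
\]
Suppose that the proposition is false. Then for all small $\eps$ the right-hand side $\eps^{2\beta}\chi_0f^{(D)}$ has an admissible solution with $[\nabla v]_{1/k}\le M$. Multiply it by $\pm\eps^{-\beta}$ and use Lemma \ref{l:convex}. We obtain an admissible solution for $f^{(D)}$ in $B_1$ with $[\nabla v]_{1/k}\le M\eps^{-\beta}$, which is strictly convex on every segment in $\{f^{(D)}>0\}$.

\medskip
\emph{Step 2: Choice of a disc.}
The discs $K_i$ and their successive rescaled copies form a tree of depth $D$ with root $B_1$. For a disc $K$ of this tree with radius $r$, put $\omega(K)=r^{-1}\osc_K\nabla v$. The right-hand side equals $1$ on the outer annulus of $K$ with radii $\frac9{10}r$ and $r$, so \eqref{e:weak} gives $\omega(K)\ge c$. Also $\omega(B_1)\le\eps^{-\Gamma}$.

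Suppose that every disc $K$ of depth less than $D$ had a child $K'$ with $\omega(K')<e^{-\Gamma-1}\omega(K)$. We would then reach a disc with $\omega\le\eps^{-\Gamma}e^{-(\Gamma+1)D}\le C\eps$, which is impossible. So some disc $B_r(z_0)$ of depth less than $D$ has no such child. We replace $v$ by $r^{-2}v(z_0+r\,\cdot\,)$ and subtract its tangent plane at the origin. Since $r\ge\eps^L$, the new function is an admissible solution in $B_1$ with right-hand side $f=f^{(j)}$ for some $j\ge1$, and
\begin{equation}\label{e:bounds}
\|\nabla v\|_0+[\nabla v]_{1/k}\le\eps^{-\Gamma},\qquad
\omega:=\osc_{B_1}\nabla v\ge c,\qquad \osc_{K_i}\nabla v\ge c\,\omega\quad(1\le i\le4).
\end{equation}

\medskip
\emph{Step 3: Choice of an edge.}
Along a sequence $\eps\to0$, the functions $v/\omega$ converge uniformly to a Lipschitz function $V$. We stay on this sequence from now on, and constants may depend on it. The limit $V$ is convex on every segment in $B_{2d}(O_i)\setminus K_i$.

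We claim that $V$ is affine on at most one of the three segments at $O_i$. Suppose that it is affine on two of them. Let $l$ be an affine function which supports $V$ at $O_i$ on a small disc. Then $V=l$ on both segments, hence near $O_i$. By convexity, $\nabla v/\omega\to\nabla l$ uniformly near $O_i$. As $f=1$ there, \eqref{e:weak} implies $\omega\to\infty$.

Now apply Lemma \ref{l:mono}(i) to the squares of side $2d$ centred at $O_i$, in all orientations. Along every line in $B_d(O_i)$, the derivative of $v/\omega$ in the direction of the line is nondecreasing up to an error $6d/\omega\to0$. Thus $V$ is convex on $B_d(O_i)$, and so $V=l$ on $B_{d/4}(O_i)$. The same almost monotonicity shows, for unit vectors $e$ and $z\in B_{d/8}(O_i)$, that
\[
\frac{\partial_ev(z)}\omega\le\frac{v(z+de/8)-v(z)}{\omega d/8}+o(1)=\partial_el+o(1).
\]
Hence $\nabla v/\omega\to\nabla l$ uniformly on $K_i$. This contradicts \eqref{e:bounds} and proves the claim.

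There are six edges and only four vertices. So there is an edge $e$ such that $V$ is not affine on either of its two segments $I_{e,i}$. From now on we use the coordinates of $e$. On these two segments choose points
\[
x_-<x_-'<-\tfrac15,\qquad \tfrac15<x_+'<x_+
\]
at which $V(\cdot,0)$ is differentiable, with different derivatives at $x_\pm$ and $x_\pm'$. Let $R=[x_-,x_+]\times[-H,H]$. For small $\eps$ we have $f=f_0+\delta$ on $R$. Define
\[
m_-=\max_{|t|\le H}p(x_-,t),\qquad m_+=\min_{|t|\le H}p(x_+,t).
\]
On the two segments, the convex functions $v(\cdot,t)/\omega$ converge to $V(\cdot,0)$, uniformly for $|t|\le H$. Their derivatives therefore converge at the four chosen points. Since $\omega\ge c$, there is $\kappa>0$, independent of $\eps$, with
\begin{equation}\label{e:gap}
p(x_-',t)\ge m_-+\kappa,\qquad p(x_+',t)\le m_+-\kappa\qquad\text{for }|t|\le H .
\end{equation}

\medskip
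\emph{Step 4: Location of the level sets of $p$.}
For $m\in\R$ and $|t|\le H$ let
\[
X(m,t)=x_-+\big|\{x\in[x_-,x_+]:p(x,t)<m\}\big| .
\]
This function is bounded and nondecreasing in $m$. Given $\psi\in C_c^\infty(]m_-,m_+[\,\times\,]-H,H[)$, apply Lemma \ref{l:identity} to $\Phi(p,t)=\int_p^\infty\psi(m,t)\,dm$. By Fubini's theorem, in the sense of distributions on this rectangle,
\begin{equation}\label{e:X}
X_{tt}+X_{mm}=\partial_m^2\sigma,\qquad \sigma(m,t)=\int_{\{p(\cdot,t)<m\}}(1-f)\,dx .
\end{equation}
The function $\sigma$ is bounded by $C$ and is supported in $\{|t|\le\eps\}$.

For $\tau\in\{T,H/2\}$, let $X^\tau$ be the bounded harmonic function on $\R\times\,]-\tau,\tau[$ with boundary values $X(\cdot,\pm\tau)$. It is nondecreasing in $m$, and its derivatives of order $i$ are bounded by $C_i\tau^{-i}$ on $\{|t|\le\tau/2\}$. We claim that
\begin{equation}\label{e:close}
|X-X^\tau|\le C(\eps/\tau)^{1/3}\qquad\text{if }|t|\le\eps\text{ and }m_-+\tfrac\kappa5\le m\le m_+-\tfrac\kappa5 .
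\end{equation}
Let $u$ be the mollification of $X-X^\tau$ in the variable $m$ at scale $\lambda=\eps^{1/3}\tau^{2/3}$. It is bounded and continuous, and vanishes for $t=\pm\tau$. By \eqref{e:X}, $|\Delta u|\le C\lambda^{-2}\mathbf 1_{|t|\le\eps}$ away from $m_\pm$. Let $y$ solve $y''=-\mathbf 1_{|t|\le\eps}$ with $y(\pm\tau)=0$, so that $0\le y\le\eps\tau$. Let $\bar m\in[m_-+\frac\kappa6,m_+-\frac\kappa6]$. On the rectangle $\{|m-\bar m|\le\kappa/10,\ |t|\le\tau\}$, the maximum principle gives
\[
|u|\le C\lambda^{-2}y(t)+C\,\frac{\cosh((m-\bar m)/\tau)}{\cosh(\kappa/(10\tau))}\cos(t/\tau).
\]
Hence $|u(\bar m,t)|\le C(\eps/\tau)^{1/3}$. By monotonicity, $X(m,t)$ lies between the values of its mollification at $m-\lambda$ and $m+\lambda$. The function $X^\tau$ changes by at most $C\lambda/\tau=C(\eps/\tau)^{1/3}$ over such distances. This proves \eqref{e:close}.

Put $\Xi(m)=X^{H/2}(m,0)$ and $I=[m_-+\frac\kappa4,m_+-\frac\kappa4]$. The function $\Xi$ is nondecreasing, with Lipschitz constant $C/H$. By \eqref{e:close},
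\begin{equation}\label{e:Xi}
|X(m,t)-\Xi(m)|+|X^T(m,t)-\Xi(m)|=o(1)\qquad\text{for }m\in I,\ |t|\le\eps .
\end{equation}
Apply Lemma \ref{l:mono}(i) on $R\cap\{|t|\le\eps\}$. It shows that $p(x,t)\le m$ implies $x\le X(m+7\eps,t)$, and that $p(x,t)\ge m$ implies $x\ge X(m-6\eps,t)$. Thus, uniformly for $m\in I$ and $|t|\le\eps$,
\begin{equation}\label{e:confine}
p(x,t)\le m\ \Rightarrow\ x\le\Xi(m)+o(1),\qquad p(x,t)\ge m\ \Rightarrow\ x\ge\Xi(m)-o(1).
\end{equation}

By \eqref{e:gap} and \eqref{e:confine}, $\Xi(m_-+\frac\kappa2)\le-\frac15+o(1)$ and $\Xi(m_+-\frac\kappa2)\ge\frac15-o(1)$. We can therefore choose $m_0,\dots,m_4\in[m_-+\frac\kappa2,m_+-\frac\kappa2]$ with
\[
\Xi(m_1)=-\tfrac16,\quad\Xi(m_2)=-\tfrac1{32},\quad\Xi(m_0)=0,\quad\Xi(m_3)=\tfrac1{32},\quad\Xi(m_4)=\tfrac16 .
\]
For $1\le i\le4$ let $J_i=\,]m_i-\eta,m_i+\eta[\,\subset I$. Here $\eta=cH$, with $c$ so small that $\Xi$ oscillates by at most $\frac1{100}$ on each $J_i$. The intervals $J_1,J_4$ correspond to levels of $p$ outside the well. The intervals $J_2,J_3$ correspond to levels in its central part, on either side of the bump.

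\medskip
\emph{Step 5: The Legendre transform.}
We show that $p$ is nondecreasing in $x$ on $R$. For $|t|\ge\eps/2$ this follows from convexity. On $R\cap\{|t|\le\eps/2\}$ we have $f=f_0$. If $f_0\ge0$ on a horizontal segment, then $f_0>0$ on its vertical translates with slightly larger $|t|$, by the choice of $b$. So $p$ is nondecreasing on the segment, by continuity. Moreover $f_0$ is nonincreasing in $x$ for $x\le\frac1{16}$, and \eqref{e:confine} gives $\{p<m_0\}\subset\{x\le\frac1{16}\}$. By Lemma \ref{l:mono}(ii), $\min(p,m_0)$ is nondecreasing in $x$. After the reflection $x\mapsto-x$, the same argument applies to $\max(p,m_0)$. Hence $p$ is nondecreasing.

Consider the Lipschitz function
\[
W(m,t)=\max_{x_-\le x\le x_+}\big(mx-v(x,t)\big).
\]
Almost everywhere $W_m=X$ and $W_t=-Q$, where $Q(m,t)=q(X(m,t),t)$. The nonnegative measures $\partial_xp_\ell$ converge weakly to $\partial_xp$. On each horizontal line, $\partial_xp$ is the image of Lebesgue measure under $X(\cdot,t)$. So if $\Theta(x,t,p,q)$ is continuous and vanishes unless $(p,t)$ lies in a compact subset of $]m_-,m_+[\,\times\,]-H,H[$, then
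\begin{equation}\label{e:change}
\lim_{\ell\to0}\int_R\Theta(x,t,p_\ell,q_\ell)\,dp_\ell\wedge dt=\iint\Theta(X,t,m,Q)\,dm\,dt .
\end{equation}

Let $g(x,t)=\int_0^xf_0(s,t)\,ds$ for $x\in\R$. For smooth $v$ and a test function $\psi(m,t)$,
\[
d\big(\psi(p,t)(q\,dp+g\,dt)\big)=(\psi_mg-\psi_tq)\,dp\wedge dt+\psi\,(f_0-\det D^2v)\,dx\wedge dt .
\]
We integrate this identity for $v_\ell$, and use \eqref{e:change} and Lemma \ref{l:chain}. For all $\psi\in C_c^\infty(]m_-,m_+[\,\times\,]-H,H[)$ we get
\begin{equation}\label{e:W}
\iint\big(\psi_tW_t+\psi_m\,g(W_m,t)\big)\,dm\,dt=\int_R\psi(p,t)\,\delta\,dx\,dt .
\end{equation}

\medskip
\emph{Step 6: A smooth approximate solution.}
Fix a large integer $n$. From now on constants may depend on $n$. We call a quantity \emph{negligible} if it is bounded by $C(n)\eps^{c_0n-C_0}$, where $c_0,C_0>0$ do not depend on $n$.

Write $g(x,t)=x-G(x,t)$. Then $G$ is supported in $\{|t|\le\eps\}$, and all its $x$-derivatives are bounded independently of $\eps$. Let $\mathcal G$ be the operator which gives the bounded solution of $\Delta u=\phi$ in $\R\times\,]-T,T[$ with zero boundary values. It commutes with $\partial_m$. Comparison with the function $y$ of Step 4 gives $\|\mathcal G\phi\|_0\le\eps T\|\phi\|_0$ if $\phi$ is supported in $\{|t|\le\eps\}$.

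Let $U_0$ be the Poisson integral of $W(\cdot,\pm T)$ in this strip, so that $\partial_mU_0=X^T$. Define
\[
U_{i+1}=U_0+\mathcal G\big[\partial_m\big(G(X_i,t)\big)\big],\qquad X_i=\partial_mU_i .
\]
We use the norms $\|u\|_{(r)}=\sum_{j\le r}T^j\sup_{|t|\le\eps}|\partial_m^ju|$. We have $\|X_0\|_{(r)}\le C_r$ and $\|X_1-X_0\|_{(r)}\le C_r\eps/T$. For $i\ge1$,
\[
\|X_{i+1}-X_i\|_{(r)}\le C\frac\eps T\,\|G(X_i,t)-G(X_{i-1},t)\|_{(r+2)} .
\]
By induction on $i$, $\|X_{i+1}-X_i\|_{(r)}\le C(i,r)(\eps/T)^{i+1}$ for all $r$. Put
\[
U=U_n,\qquad\bar X=U_m,\qquad\bar Q=-U_t .
\]
Then
\begin{equation}\label{e:U}
U_{tt}+\partial_m\big(g(\bar X,t)\big)=E:=\partial_m\big(G(X_{n-1},t)-G(X_n,t)\big),\qquad|E|\le CT^{-1}(\eps/T)^n,
\end{equation}
so $E$ is negligible. By \eqref{e:Xi},
\begin{equation}\label{e:Xbar}
|\bar X(m,t)-\Xi(m)|=o(1)\qquad\text{for }m\in I,\ |t|\le\eps .
\end{equation}
By \eqref{e:X}, $X$ is harmonic near $]m_-,m_+[\,\times\{\pm T\}$. Hence $U$ is smooth on $I\times[-T,T]$, up to the boundary.

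Now set
\[
\varphi=W-U,\qquad Z=\varphi_m=X-\bar X,\qquad Y=-\varphi_t=Q-\bar Q .
\]
On $I\times[-T,T]$ the function $\varphi$ is Lipschitz and vanishes for $t=\pm T$. By \eqref{e:bounds} we have $|Z|\le C$, $|\varphi|\le C\eps^{-\Gamma}$ and $|I|\le C\eps^{-\Gamma}$. Subtracting \eqref{e:U} from \eqref{e:W} gives
\begin{equation}\label{e:phi}
\iint\Big(\psi_t\varphi_t+\psi_m\big(g(X,t)-g(\bar X,t)\big)\Big)\,dm\,dt=\int\psi(p,t)\,\delta\,dx\,dt+\iint\psi E\,dm\,dt .
\end{equation}
By approximation, this holds for all Lipschitz $\psi$ which vanish on the boundary of $I\times[-T,T]$ and are extended by zero.

Put $F(t)=1-2b(t/\eps)$, $F_2=F_3=F$ and $F_1=F_4=1$. By \eqref{e:Xi} and \eqref{e:Xbar}, for $m\in J_i$ we have $f_0(\cdot,t)=F_i(t)$ on the interval between $X(m,t)$ and $\bar X(m,t)$. The same holds with $F$ for all $m$ between $J_2$ and $J_3$. By \eqref{e:confine}, the values of $p$ on the support of $\delta$ lie between $J_2$ and $J_3$.

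\medskip
\emph{Step 7: The flux estimate.}
Fix $\chi\in C_c^\infty(]-1,1[)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$. Let $c_i(m)$ be the multiple of $\chi((m-m_i)/\eta)^n$ with integral one. Our aim is to show that
\begin{equation}\label{e:small}
\iint(c_2+c_3)\,\varphi^2\,dm\,dt\quad\text{is negligible.}
\end{equation}

First take $\psi=c_i\varphi$ in \eqref{e:phi}. This gives
\[
\iint c_i(Y^2+F_iZ^2)=\frac12\iint c_i''F_i\varphi^2+\iint c_i\varphi E .
\]
We have $|c_i''|\le C\eta^{-3}\chi^{n-2}$. Distinguishing whether or not $\chi$ exceeds a large multiple of $T/\eta$, we find
\[
|c_i''|\le T^{-2}c_i+C\eta^{-3}(T/\eta)^{n-2}.
\]
The last term is negligible, because $T/\eta\le C\eps^{1/4}$. We also have $|F_i|\le1$ and the Poincar\'e inequality $\int\varphi^2dt\le T^2\int Y^2dt$. Therefore
\begin{equation}\label{e:lagr}
\iint c_i(Y^2+F_iZ^2)\le\frac12\iint c_iY^2+\text{negligible}.
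\end{equation}
Define the fluxes
\[
\mathcal F_i=\frac12\iint c_i(Y^2-F_iZ^2)=\iint c_iY^2-\frac12\iint c_i(Y^2+F_iZ^2).
\]
Since $F_1=F_4=1$, inequality \eqref{e:lagr} shows that $\mathcal F_1$ and $\mathcal F_4$ are negligible. It also shows that
\begin{equation}\label{e:coercive}
\frac34\iint c_iY^2\le\mathcal F_i+\text{negligible},\qquad i=2,3 .
\end{equation}

It remains to compare $\mathcal F_2$ with $\mathcal F_1$, and $\mathcal F_3$ with $\mathcal F_4$. We return to the variables $(x,t)$ and regard
\[
Z=x-\bar X(p,t),\qquad Y=q-\bar Q(p,t),\qquad P=\int_{\bar X(p,t)}^x(x-s)f_0(s,t)\,ds
\]
as functions of $(x,t,p,q)$. Under \eqref{e:change}, $Z$ and $Y$ agree with their earlier definitions, and $P=\frac12F_iZ^2$ for $m\in J_i$. Consider the form
\[
\vartheta=ZY\,dp-\big(\tfrac12Y^2-P\big)\,dt .
\]
Note that $P_x=g(x,t)-g(\bar X,t)$ and $P_p=-Z\,\partial_m(g(\bar X,t))$. For smooth $v$ this gives
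\begin{align*}
d\vartheta={}&Y\Big(dx\wedge dp-dq\wedge dt+(\bar X_t+\bar Q_m)\,dp\wedge dt\Big)+Z\,dq\wedge dp\\
&+Z\Big(\bar Q_t-\partial_m\big(g(\bar X,t)\big)\Big)\,dp\wedge dt+\big(g(x,t)-g(\bar X,t)\big)\,dx\wedge dt .
\end{align*}
The first bracket vanishes by \eqref{e:forms} and the definition of $\bar X,\bar Q$. Using \eqref{e:U} we obtain
\begin{equation}\label{e:dtheta}
d\vartheta=\big(S+Z(f_0-\det D^2v)\big)\,dx\wedge dt-ZE\,dp\wedge dt,
\end{equation}
where
\[
S=\int_{\bar X(p,t)}^x\big(f_0(s,t)-f_0(x,t)\big)\,ds .
\]
If $f_0(\cdot,t)$ is nonincreasing between $x$ and $\bar X$, then $S\ge0$, whichever of the two points is larger. If it is nondecreasing there, then $S\le0$.

Let $\zeta\ge0$ be the compactly supported function with $\zeta'=c_1-c_2$, and let $\mu\in C_c^\infty(]-T,T[)$. We integrate $d(\mu(t)\zeta(p)\vartheta)$ for $v_\ell$ and let $\ell\to0$, using \eqref{e:dtheta}, \eqref{e:change} and Lemma \ref{l:chain}. The bump does not contribute, since $\zeta(p)=0$ on its support. The result is
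\[
\iint\mu\zeta'\big(\tfrac12Y^2-P\big)\,dm\,dt=\int\mu\,\zeta(p)S\,dx\,dt-\iint\big(\mu\zeta ZE+\mu'\zeta ZY\big)\,dm\,dt .
\]
Now let $\mu$ increase to $1$, with $\int|\mu'|\le2$. The term containing $\mu'$ tends to zero, because $Y$ is bounded and $Z$ is continuous near $t=\pm T$ and vanishes there. Thus
\[
\mathcal F_1-\mathcal F_2=\int\zeta(p)S\,dx\,dt-\iint\zeta ZE\,dm\,dt .
\]
For $|t|\ge\eps$ we have $S=0$. For $|t|\le\eps$ and $\zeta(p)\ne0$, both $x$ and $\bar X(p,t)$ are negative, by \eqref{e:confine} and \eqref{e:Xbar}. There $f_0$ is nonincreasing, so $S\ge0$. Hence $\mathcal F_2\le\mathcal F_1+\text{negligible}$.

With $\zeta'=c_3-c_4$ the same argument gives $S\le0$, and so $\mathcal F_3\le\mathcal F_4+\text{negligible}$. Now \eqref{e:small} follows from \eqref{e:coercive} and the Poincar\'e inequality.

\medskip
\emph{Step 8: The bump emits a wave.}
For $\xi\ge0$ let $u$ solve
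\[
u''=\xi^2Fu,\qquad u(-T)=0,\qquad u'(-T)>0 .
\]
For $\xi=0$ it has no zero in $]-T,T]$. We have $F\le-\frac12$ on an interval of length $c\eps$, so by Sturm comparison $u$ has such a zero when $\xi=C/\eps$. Let $\xi\le C/\eps$ be the least value for which this happens. Then $u\ge0$ on $[-T,T]$, and zeros of $u$ are simple. Hence $u>0$ on $]-T,T[$ and $u(T)=0$.

Normalize $u$ so that $\max u=1$. The maximum is attained in $[-\eps,\eps]$, because $u$ is strictly convex outside this interval. The function $r=u'/u$ is finite on $[-2\eps,2\eps]$ and satisfies $|r'+r^2|\le C\eps^{-2}$ there. This forces $|r|\le C/\eps$ on $[-\eps,\eps]$, since otherwise $r$ would blow up within distance $\eps$. Consequently $u\ge c$ on $[-\eps,\eps]$.

Let $m_*=p(0,\frac34\eps)$. Choose a cutoff $\zeta(m)$ which is supported in $[m_2-\frac\eta2,m_3+\frac\eta2]$, equals $1$ on $[m_2+\frac\eta2,m_3-\frac\eta2]$, and satisfies $\eta|\zeta'|+\eta^2|\zeta''|\le C$. We test \eqref{e:phi} with
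\[
\psi(m,t)=\zeta(m)\cos\big(\xi(m-m_*)\big)\,u(t).
\]
On the support of $\psi$ we have $g(X,t)-g(\bar X,t)=F\varphi_m$. So the left-hand side of \eqref{e:phi} equals
\[
-\iint\varphi\,(\psi_{tt}+F\psi_{mm})=-\iint\varphi Fu\Big(\zeta''\cos\big(\xi(m-m_*)\big)-2\xi\zeta'\sin\big(\xi(m-m_*)\big)\Big).
\]
Where $\zeta'$ or $\zeta''$ is nonzero, we have $c_2+c_3\ge c/\eta$. By \eqref{e:small} and the Cauchy--Schwarz inequality, this integral is negligible. So is $\iint\psi E$.

On the support of $\delta$, the bound \eqref{e:bounds} gives $|p-m_*|\le\eps^{-\Gamma}h^{1/k}=\eps^2$. Hence $\psi(p,t)\ge c$ there, and \eqref{e:phi} yields
\[
c\,h^{k+2}\le\int\psi(p,t)\,\delta\,dx\,dt\le C(n)\,\eps^{c_0n-C_0}.
\]
The number $h$ is a fixed power of $\eps$. Choosing $n$ large and then letting $\eps\to0$ gives a contradiction.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:main}

For $j\ge1$ put $z_j=(2^{-j},0)$ and $r_j=2^{-j}/10$. The discs $B_{2r_j}(z_j)$ are pairwise disjoint. Let $f_j$ be given by Proposition \ref{p:patch} with $k=j$ and $M=M_j:=2^jr_j^{-j}$, and define
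\begin{equation}\label{e:sum}
f(z)=\sum_{j\ge1}f_j\Big(\frac{z-z_j}{r_j}\Big).
\end{equation}
The $j$-th term has $C^j$ norm at most $2^{-j}$. So the series converges in $C^\infty$, and $f$ vanishes to infinite order at the origin.

Suppose that $v$ is an admissible solution near the origin. Then $[\nabla v]_\theta<\infty$ on a smaller disc, for some $\theta\in\,]0,1[$. For large $j$, the function $v_j(z)=r_j^{-2}v(z_j+r_jz)$ is an admissible solution in $B_2$ with right-hand side $f_j$, and
\[
[\nabla v_j]_{1/j}\le4[\nabla v_j]_\theta\le4r_j^{-1}[\nabla v]_\theta\le M_j .
\]
This contradicts the choice of $f_j$ and proves the first assertion. The same argument applies to every tail of the series \eqref{e:sum}.

For the second assertion, let $\mathcal X$ be the Fr\'echet space in the theorem. For $i\ge1$, let $\mathcal X_i$ be the set of $f\in\mathcal X$ which admit a very weak solution in $B_{1/i}$ whose norm in $C^{1,2/3+1/(3i)}$ or in $W^{2,2+1/i}$ is at most $i$. Both spaces embed compactly into $C^1$, so $\mathcal X_i$ is closed. Every $f\in\mathcal X$ with an admissible solution near the origin belongs to some $\mathcal X_i$.

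Any element of $\mathcal X$ is a limit in $C^\infty$ of functions which vanish near the origin. Adding a far tail of \eqref{e:sum} to such a function changes it arbitrarily little in $C^\infty$, and produces a function outside all $\mathcal X_i$. Hence each $\mathcal X_i$ is nowhere dense. \qed

\section{Proof of Lemma \ref{l:mono}}\label{s:mono}

We begin with a weak form of the following observation for smooth solutions. At an interior extremum of $p-c(t)$ one has $v_{xx}=0$ and $v_{xt}=c'$, so that $f+(c')^2=0$.

\begin{lemma}\label{l:touch}
Let $v$ be admissible near a rectangle $R$ and let $c=c(t)$ be smooth. Suppose that the set $\Sigma$ on which $p-c(t)$ attains its maximum over $R$ lies in the interior of $R$. Then $f+(c')^2\le0$ at some point of $\Sigma$, and $f+(c')^2\ge0$ at some point of $\Sigma$. The same holds for minima.
\end{lemma}

\begin{proof}
We may assume that the maximum is zero. For small $\eta>0$ let $\phi(s)=(s+\eta)_+^4$, and apply Lemma \ref{l:identity} to $\Phi=\phi(p-c(t))$. This gives
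\[
\int_R\Big(\phi''\,\big(f+(c')^2\big)-\phi'\,c''\Big)=0,
\]
where $\phi',\phi''$ are evaluated at $p-c(t)$ and satisfy $0\le\phi'\le\eta\phi''$. The integrand vanishes outside the nonempty open set $\{p-c>-\eta\}$, which shrinks to $\Sigma$ as $\eta\to0$. If $f+(c')^2$ had a strict constant sign on $\Sigma$, the integrand would have that sign on this set for small $\eta$. This is impossible. For minima, replace $v$ and $c$ by $-v$ and $-c$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:mono}]
We treat the two parts together. For (i) let $\gamma(m)=m$ and $\sigma=3$. For (ii) let $\gamma(m)=-(m_0-m)_+^r$ and $\sigma=0$. Here $r\ge2$ is an integer with $r\theta>1$, where $\theta$ is a H\"older exponent of $p$. In both cases $\gamma$ is concave and nondecreasing, and it suffices to prove that
\[
\gamma(p(x,t))-\gamma(p(x',t))-\sigma(t-t_-)\le0\qquad\text{for }x\le x'.
\]
Suppose that the left-hand side has a positive maximum $\Delta$.

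For large $N$, let $(x,t),(x',t')\in R$ maximize
\[
\gamma(p(x,t))-\gamma(p(x',t'))-\sigma(t-t_-)-\tfrac N2(t-t')^2
\]
subject to $x\le x'$. The maximum is at least $\Delta$, and $t-t'\to0$ as $N\to\infty$. On the horizontal sides of $R$ the function $p$ is increasing, so $t$ and $t'$ stay away from $t_\pm$. Put
\[
\overline m=p(x,t),\qquad\underline m=p(x',t'),\qquad\nu=N(t-t').
\]
Then $\gamma(\overline m)-\gamma(\underline m)\ge\Delta$. Thus $\gamma'(\underline m)>0$, and $\overline m-\underline m$ is bounded below by a positive constant. By uniform continuity of $p$, for large $N$ there is $\hat x\in\,]x,x'[$ such that both $p(\hat x,t)$ and $p(\hat x,t')$ lie strictly between $\underline m$ and $\overline m$. Varying one of the two points at a time, maximality gives
\begin{align}
\gamma(p(y,s))&\le\gamma(\overline m)+(\sigma+\nu)(s-t)+\tfrac N2(s-t)^2&&\text{for }y\le\hat x,\label{e:upper}\\
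\gamma(p(y,s))&\ge\gamma(\underline m)+\nu(s-t')-\tfrac N2(s-t')^2&&\text{for }y\ge\hat x.\label{e:lower}
\end{align}

For $s$ near $t'$, apply $\gamma^{-1}$ to the right-hand side of \eqref{e:lower} and subtract $(s-t')^2$. This gives a smooth function $c(s)$ with $c(t')=\underline m$ and $c'(t')=\nu/\gamma'(\underline m)$. On a thin rectangle $[\hat x,x_+]\times[t'-\tau,t'+\tau]$, the function $p-c$ has minimum zero. The minimum is attained exactly at the points $(y,t')$ with $p(y,t')=\underline m$. These points have $y\ne\hat x$. They also have $y\ne x_+$, since $p$ is strictly increasing in $x$ near $x_+$. Write $f^-=\max(-f,0)$. By Lemma \ref{l:touch} and $f\ge-1$, there is $y'>\hat x$ with
\begin{equation}\label{e:nu1}
p(y',t')=\underline m,\qquad\gamma'(\underline m)^2f^-(y',t')\le\nu^2\le\gamma'(\underline m)^2 .
\end{equation}

If $\gamma'(\overline m)>0$, the same argument applied to \eqref{e:upper} gives $y<\hat x$ with
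\begin{equation}\label{e:nu2}
(\sigma+\nu)^2\le\gamma'(\overline m)^2f^-(y,t).
\end{equation}
If $\gamma'(\overline m)=0$, we are in case (ii) and $\overline m\ge m_0$. Then $\gamma(p(x,s))\ge\gamma(\overline m)-C|s-t|^{r\theta}$. Since $r\theta>1$, inequality \eqref{e:upper} forces $\nu=0$. So \eqref{e:nu2} holds in this case too, with $y=x$.

In case (i), \eqref{e:nu1} and \eqref{e:nu2} give $|\nu|\le1$ and $|3+\nu|\le1$. This is absurd.

In case (ii) we have $\underline m<m_0$, hence $y<y'\le x_0$. The monotonicity of $f$ gives $f^-(y,t)\le f^-(y',t')+o(1)$ as $N\to\infty$. Combining \eqref{e:nu1} and \eqref{e:nu2}, we obtain
\[
\big(\gamma'(\underline m)^2-\gamma'(\overline m)^2\big)\,f^-(y',t')\le o(1).
\]
The bracket is bounded below by a positive constant, because $(\gamma')^2=r^2|\gamma|^{2-2/r}$ and $\gamma(\overline m)-\gamma(\underline m)\ge\Delta$. Thus $f^-(y',t')\to0$. Along a subsequence, $(x,y',t)$ converges to some $(\bar x,\bar y,\bar t)$ with
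\[
\bar x\le\bar y\le x_0,\qquad f(\bar y,\bar t)\ge0,\qquad p(\bar x,\bar t)>p(\bar y,\bar t).
\]
As $f$ is nonincreasing in $x$ for $x\le x_0$, it is nonnegative on $[\bar x,\bar y]\times\{\bar t\}$. By assumption $p$ is nondecreasing on this segment, which is a contradiction.
\end{proof}

\end{document}
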